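\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\Prob}{{\mathbb P}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\calA}{{\mathcal A}}
\newcommand{\calB}{{\mathcal B}}
\new\newcommand{\calE}{{\mathcal E}}
\newcommand{\calG}{{\mathcal G}}
\newcommand{\calN}{{\mathcal N}}
\newcommand{\calR}{{\mathcal R}}
\newcommand{\bigO}{{\mathcal O}}
\newcommand{\OP}{{\mathcal O}_{\mathbb P}}
\newcommand{\ff}{{\mathfrak f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Ext}{\operatorname{Ext}}
\allowdisplaybreaks

\begin{document}

\title[Extreme values for two-dimensional Coulomb ensembles]{Extreme values of the potential for two-dimensional Coulomb ensembles}
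\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The centered potential of a planar Coulomb gas of $n$ particles is a logarithmically correlated field. We determine its maximum over a bulk region up to a bounded error, at every inverse temperature $\beta>0$. Measured from the macroscopic mean level of the potential, the maximum is $(2\beta)^{-1/2}(\log n-\frac34\log\log n)$ plus a tight random variable, as the Fyodorov--Hiary--Keating picture predicts. The proof rests on a comparison principle with the Gaussian free field, valid down to the interparticle scale, which also yields the freezing transition. As an application, we show that a curve-shaped outpost is empty below the determinantal temperature. Above that temperature it holds of the order of $\log n$ particles, and changes the leading term of the maximum.
\end{abstract}

\maketitle

\section{Introduction and main results}

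A planar Coulomb system $\{z_j\}_1^n$ creates the random potential $\sum_j\log|z-z_j|$, the logarithm of the modulus of its characteristic polynomial. This function decides how the system reacts to an inserted charge. For instance, the one-point functions and Berezin measures which Ameur and Jahic \cite{AJ} analyze for droplets with outposts are built from its exponential moments. Their analysis takes place at the determinantal temperature, along the edge of the droplet and outside it.

Here we go inside the droplet, and we allow every temperature. In the interior the centered potential is rough, and a basic question is how large it gets. The picture of Fyodorov, Hiary and Keating \cite{FHK} predicts a leading term of order $\log n$, a universal correction of order $\log\log n$, and a bounded remainder. The leading term was established in \cite{La,LLZ,P}. We prove the prediction for all three.

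We then return to outposts. A particle settles on an outpost only if it can compete with the peaks of the potential in the bulk. Our estimates for those peaks show that the determinantal temperature is the threshold at which outposts become occupied.

\subsection{Two-dimensional Coulomb ensembles}

\subsubsection{Potential theoretic background}
Put $dA=\pi^{-1}d^2z$ and $\Delta=\partial\bar\partial$. Given $\beta>0$, the ensemble is the probability measure
\begin{equation}\label{gibbs}
d\Prob_n=\frac1{Z_n}\prod_{1\le i<j\le n}|z_i-z_j|^{2\beta}\prod_{i=1}^ne^{-\beta nQ(z_i)}\,dA(z_i).
\end{equation}
The determinantal case of \cite{AJ} is $\beta=1$. (Many authors write $\beta$ for our $2\beta$.) The external potential $Q:\C\to\R\cup\{+\infty\}$ is lower semicontinuous, is finite on some open set, and satisfies $\liminf_{z\to\infty}Q(z)/\log|z|^2>1$.

Let $\sigma$ be the equilibrium measure and $S=\supp\sigma$ the droplet. We assume that $Q$ is of class $C^2$ near $S$. By \cite{ST}, we then have $d\sigma=\Delta Q\,\1_S\,dA$, and for a suitable constant the function
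\begin{equation}\label{zeta}
\zeta(z):=Q(z)-2\int\log|z-w|\,d\sigma(w)-\mathrm{const}
\end{equation}
vanishes on $S$ and is non-negative almost everywhere. The coincidence set $S^*=\{\zeta\le0\}$ is compact, and the components of $S^*\setminus S$ are called outposts.

\subsubsection{The random potential}
Our object of study is
$$U_n(z):=\sum_{j=1}^n\log|z-z_j|-n\int\log|z-w|\,d\sigma(w).$$

Fix a connected open set $\Omega$ whose closure lies in the interior of $S$, and assume that $Q$ is smooth and strictly subharmonic near $\overline\Omega$. (This means $Q\in C^\infty$ and $\Delta Q>0$.) Choose $\delta>0$ so small that the closed $100\delta$-neighbourhood of $\Omega$ has the same properties.

Let $\eta$ be a smooth radial probability density for $dA$, supported in the unit disc, and set $\eta_{x,r}(z)=r^{-2}\eta((z-x)/r)$. Fix $x_0\in\Omega$. The \emph{mean level} of the potential is the macroscopic average
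$$\bar U_n:=\int U_n\,\eta_{x_0,\delta}\,dA.$$

We write $\OP(1)$ for a tight sequence of random variables. Throughout, $V$ is a non-empty open set with $\overline V\subset\Omega$.

\subsection{Main results on extreme values}
The next three theorems require nothing of the global geometry. The droplet may be disconnected, have singular boundary points, or be accompanied by outposts.

\begin{thm}\label{maxthm}
For every $\beta>0$,
$$\max_{\overline V}U_n=\bar U_n+m_n+\OP(1),\qquad m_n:=\frac1{\sqrt{2\beta}}\Big(\log n-\frac34\log\log n\Big).$$
\end{thm}

We deduce this from the following description of the freezing transition.

\begin{thm}\label{freeze}
For all $\beta>0$ and $\gamma>0$,
$$\log\int_Ve^{\gamma\sqrt{2\beta}\,(U_n-\bar U_n)}\,dA=a_n(\gamma)+\OP(1),$$
where
$$a_n(\gamma):=\begin{cases}\frac{\gamma^2}4\log n,&\gamma<2,\\[2pt]
\log n-\frac12\log\log n,&\gamma=2,\\[2pt]
(\gamma-1)\log n-\frac{3\gamma}4\log\log n,&\gamma>2.\end{cases}$$
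\end{thm}

\subsection{Comparison with the Gaussian free field}
For $n^{-1/2}\le\eps\le\delta$ and $x\in\overline\Omega$, put $u_x=\eta_{x,\eps}-\eta_{x_0,\delta}$. The smoothed and recentered potential is
$$h(x):=\int U_n\,u_x\,dA.$$
Its Gaussian counterpart is the continuous Gaussian field $\Gamma$ on $\overline\Omega$ with mean and covariance
\begin{align*}
\mathsf m(x)&=\frac{2-\beta}{4\beta}\int u_x\log\Delta Q\,dA,\\
\mathsf C(x,y)&=\frac1{2\beta}\iint\log\frac1{|z-w|}\,u_x(z)u_y(w)\,dA(z)\,dA(w).
\end{align*}

Given real numbers $\lambda_1,\dots,\lambda_k$ and non-zero finite positive measures $\nu_1,\dots,\nu_k$ on $\overline\Omega$, define for $\varphi\in C(\overline\Omega)$
$$L_i(\varphi):=\log\int e^{\lambda_i\varphi}\,d\nu_i,\qquad L:=(L_1,\dots,L_k).$$

\begin{thm}\label{comp}
Let $\psi:\R^k\to(0,\infty)$ be of class $C^2$. Suppose that $|\nabla\psi|+|\nabla^2\psi|\le B\psi$ and $|\lambda_i|\le B$ for some constant $B$. Then, for all large $n$ and all $n^{-1/2}\le\eps\le\delta$,
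$$\big|\log\E\,\psi(L(h))-\log\E\,\psi(L(\Gamma))\big|\le C(\eps\sqrt n)^{-1/200}.$$
The constant depends on $k$, $B$ and the data of Section 1.1, but not otherwise on $\psi$, and not on $n$, $\eps$ or the measures $\nu_i$.
\end{thm}

\begin{rem}
At the interparticle scale $\eps=n^{-1/2}$, the two expectations agree up to a bounded factor. If $\eps\sqrt n\to\infty$, however slowly, their ratio tends to $1$. In that regime any limit law for $L(\Gamma)$, with any centering, holds also for $L(h)$; to see this, take $\psi-1$ small and compactly supported.
\end{rem}

\subsection{The mean level and the effect of an outpost}
It is through $\bar U_n$ that the global geometry enters. Call the droplet \emph{regular} if it is connected, its boundary consists of finitely many disjoint smooth Jordan curves, and $Q$ is smooth and strictly subharmonic near $S$.

\begin{thm}\label{reg}
If the droplet is regular and $S^*=S$, then $\bar U_n=\OP(1)$. Hence $\max_{\overline V}U_n=m_n+\OP(1)$ for every $\beta>0$.
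\end{thm}

For example, take $Q=|z|^2$ and $\beta=1$. If $G_n$ is a complex Ginibre matrix with entries of variance $1/n$ and $0<r<1$, we obtain
$$\max_{|z|\le r}\Big(\log|\det(G_n-z)|-\frac n2(|z|^2-1)\Big)=\frac1{\sqrt2}\Big(\log n-\frac34\log\log n\Big)+\OP(1).$$

We next add an outpost of the shape considered in \cite{AC,AJ}. Let $C_1$ be the outer boundary of a regular droplet, and let $r_1$ be its capacity. Let $\phi_1(z)=z/r_1+\bigO(1)$ map $\Ext C_1$ conformally onto the exterior of the unit disc. Assume that
$$S^*=S\cup C_2,\qquad C_2=\{|\phi_1|=r_2/r_1\},\qquad r_2>r_1,$$
and that $Q$ is smooth and strictly subharmonic near $C_2$. The second compatibility condition of \cite{AC,AJ} is not needed. Let $Y_n$ be the number of particles in a fixed ring
$$\calR=\{s_1<|\phi_1|<s_2\},\qquad 1<s_1<r_2/r_1<s_2<\infty.$$

\begin{thm}\label{outthm}
If $\beta>1$, then $\Prob_n(Y_n=0)\to1$, and if $\beta=1$, then $Y_n=\OP(1)$. In both cases $\max_{\overline V}U_n=m_n+\OP(1)$. If $\beta<1$, then, in probability,
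$$\frac{Y_n}{\log n}\to\frac{1-\beta}{4\beta\log(r_2/r_1)},\qquad\frac{\max_{\overline V}U_n}{\log n}\to\frac1{\sqrt{2\beta}}+\frac{1-\beta}{4\beta}.$$
\end{thm}

\subsection{Comments and related work}
For the circular $\beta$-ensemble, the analogue of Theorem \ref{maxthm} is due to Chhaibi, Madaule and Najnudel \cite{CMN}, and convergence in law to Paquette and Zeitouni \cite{PZ}. Those proofs use the Szeg\H{o} recursion with independent coefficients, which is not available in the plane.

In two dimensions, the question of comparing the maximum with that of a Gaussian free field was raised in \cite[Section 1]{LS}. The first-order asymptotics were proved by Lambert \cite{La} for the Ginibre ensemble, by Lambert, Lebl\'e and Zeitouni \cite{LLZ} for every $\beta$, and by Peilen \cite{P} for general potentials. Convergence to subcritical multiplicative chaos is known for random normal matrices \cite{BDHK} and for matrices with independent entries \cite{CL}. To our knowledge, the term $-\frac34\log\log n$ had not been established for any $\beta$ or $Q$, the Ginibre ensemble included.

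For $\beta=1$, and under both compatibility conditions, $Y_n$ has an asymptotic Heine distribution \cite{AC}; see also \cite{ACC,AJ,N}. This is more precise than the case $\beta=1$ of Theorem \ref{outthm}, whose new content concerns $\beta\ne1$.

Several of our tools are adapted from earlier work. Screening of electric fields goes back to \cite{SS,LS0}, and the bootstrap on scales to \cite{Le,BBNY0,AS}. The control of the anisotropy by transport and comparison of free energies is the method of \cite{LS,BBNY,Se}. Our use of Ward's identity follows \cite{AHM}. Gaussian interpolation is Kahane's device \cite{K}; compare \cite{NPV} for a non-Gaussian version.

The new step is to prove local equilibrium, with uniform constants, after multiplying $\Prob_n$ by \emph{any} weight whose logarithm is Lipschitz in the supremum norm of $h$. A weight that singles out the location of the maximum is of this type. Ward's identity then becomes a Gaussian integration by parts formula whose errors are summable over all scales, and no barrier or second moment estimates are needed for the gas. Since the existing local laws do not cover such weights, we prove from scratch everything we use about the gas.

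Two questions remain open here. We do not prove that the centered maximum converges in law, and we do not treat regions $V$ that reach the edge of the droplet.

\subsection{Plan of this paper}
Section \ref{secen} introduces the electric energy and its behaviour under transport. In Section \ref{secfree} we compute the free energy of a large square, and in Section \ref{secloc} we establish local equilibrium. Theorem \ref{comp} is proved in Section \ref{seccomp}, Theorems \ref{maxthm} and \ref{freeze} in Section \ref{secmax}, and Theorems \ref{reg} and \ref{outthm} in Section \ref{secout}.

\section{Energy and transport}\label{secen}

In Sections \ref{secen}--\ref{seccomp} all lengths are multiplied by $\sqrt n$. The equilibrium measure becomes a density of total mass $n$, and $\zeta$ is rescaled accordingly:
$$\mu(z)=(\Delta Q\cdot\1_S)(z/\sqrt n),\qquad\zeta_n(z)=n\zeta(z/\sqrt n).$$
In this section and the next, $\mu$ may also stand for another bounded non-negative density.

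Densities, the area $|O|$ of a set and the $L^2$-norm $\|\cdot\|$ all refer to $dA$. The operators $\nabla$ and $\dv$ are the usual real ones. If $\Lambda$ is a square, $k\Lambda$ is the concentric square with $k$ times the side. Constants $c,C>0$ may change from line to line.

A finite configuration $X$ is identified with its counting measure, so $X(f)=\sum_{z\in X}f(z)$. We let $dX$ be the measure which equals $dA^{\otimes N}/N!$ on $N$-point configurations. For $\Phi\ge0$,
\begin{equation}\label{tail}
\int_{X\subset O}e^{-\beta\Phi(X)+C\#X}\,\1_{\{\Phi(X)+\#X\ge T\}}\,dX\le e^{-\beta T+C'|O|},
\end{equation}
since $\int_{X\subset O}s^{\#X}dX=e^{s|O|}$. If a random configuration has density $p$ relative to $dX$, then Jensen's inequality gives, for real $\Phi$,
\begin{equation}\label{jensen}
\log\int e^{-\Phi}\,dX\ge-\E\log p(X)-\E\,\Phi(X).
\end{equation}

\subsection{Electric fields}
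Let $g(z)=-\log|z|$ and $\calE(\nu,\nu')=\iint g(z-w)\,d\nu(z)\,d\nu'(w)$, and write $\calE(\nu)=\calE(\nu,\nu)$. If $\nu\in L^2$ has compact support and integral zero, then
\begin{equation}\label{thomson}
\calE(\nu)=\min\{2\|E\|^2\,;\,\dv E=\nu\},
\end{equation}
and the minimizer is $-\frac12\nabla g*\nu$.

When $\#X=\int\mu\,dA$, set
$$F(X,\mu):=\iint_{z\ne w}g(z-w)\,d(X-\mu)(z)\,d(X-\mu)(w).$$
By \eqref{zeta}, the ensemble \eqref{gibbs} has density proportional to $e^{-\beta F(X,\mu)-\beta X(\zeta_n)}$.

We smear each particle by $\eta$. The kernels $g_1=g-g*\eta$ and $g_2=g-g*\eta*\eta$ are non-negative and vanish for $|z|\ge1$ and $|z|\ge2$, respectively. They satisfy $|\nabla^jg_i(z)|\le C|z|^{-j}$ for $j=1,2$. Let $b_\mu=(g*\eta*\eta)(0)+2g_1*\mu$, a bounded function. For a set $O$ and a vector field $E$, define
\begin{align*}
H_O(X,E)&:=2\int_O|E|^2\,dA+\sum_{z\ne w\in X\cap O}g_2(z-w),\\
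F_O(X,E,\mu)&:=H_O(X,E)-\sum_{z\in X\cap O}b_\mu(z).
\end{align*}
Let $E_X$ be the minimizer in \eqref{thomson} for $\nu=\eta*X-\mu$. Expanding $\calE(\eta*X-\mu)$, we find
\begin{equation}\label{split}
F(X,\mu)=F_\C(X,E_X,\mu)\le F_\C(X,E,\mu)\quad\text{whenever}\quad\dv E=\eta*X-\mu.
\end{equation}

Finally, let $N_X(z)$ be the number of points of $X$ within distance $10$ of $z$, and define the \emph{energy density}
$$\mathsf e:=|E_X|^2+N_X^2.$$
Since $g_2\ge1$ near the origin,
\begin{equation}\label{count}
\|N_X\|^2\le C\Big(\#X+\sum_{z\ne w\in X}g_2(z-w)\Big).
\end{equation}

\begin{lem}\label{solve}
Let $\nu\in L^2$ have integral zero and be supported in a square $\Lambda$ of side $\ell\ge2$. Then $\nu=\dv\xi$ for a field $\xi$ supported in $\Lambda$ with
$$\|\xi\|\le C\min\Big\{\ell\|\nu\|,\ \calE(\nu)^{1/2},\ \log\ell\sum_q\|\nu\|_{L^2(q)}\Big\}.$$
The sum is over a partition of $\Lambda$ into squares $q$ of side between $1$ and $2$.
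\end{lem}

\begin{proof}
By duality, the least possible norm is the supremum of $\int f\nu\,dA$ over all $f$ of mean zero on $\Lambda$ with $\|\nabla f\|_{L^2(\Lambda)}\le1$. The first bound is Poincar\'e's inequality. The second follows on extending $f$ to $\C$ with $\|\nabla f\|\le C$. For the third, compare the means of $f$ over a chain of $\bigO(\log\ell)$ nested squares leading from $q$ to $\Lambda$. This gives $\|f\|_{L^2(q)}\le C\log\ell$.
\end{proof}

\begin{lem}\label{fill}
Let $0\le\varpi\le C_0$ be a density of integer mass $m\ge1$, supported in a square of side $r\ge2$. There is a random $m$-point configuration $X$ with intensity $\varpi$, pair intensity at most $\varpi\otimes\varpi$, and density $p\le C_0^m$, whose energy relative to the background $\varpi$ satisfies
$$\E H_\C(X,E_X)\le C\min\{r^2,m\log r\}.$$
\end{lem}

\begin{proof}
Parametrize the square by Hilbert's curve on $[0,r^2]$. This curve preserves area and is H\"older continuous of order $\frac12$, with an absolute constant. Cut $[0,r^2]$ into intervals $I_1,\dots,I_m$ whose images have $\varpi$-mass one. Let $\varpi_j$ be the restriction of $\varpi$ to the $j$-th image, and pick one point from each $\varpi_j$ independently. Then
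$$\E F(X,\varpi)=-\sum_j\calE(\varpi_j)\le\sum_j\log\big(C\operatorname{length}(I_j)^{1/2}\big)\le\frac m2\log\frac{Cr^2}m.$$
It remains to note that $H_\C(X,E_X)\le F(X,\varpi)+Cm$.
\end{proof}

\subsection{Transport and Ward's identity}
Let $v$ be a smooth, compactly supported vector field. Put $T_\tau=\mathrm{id}+\tau v$ and $J_\tau(X)=\prod_{z\in X}\det DT_\tau(z)$, and let $\mu_\tau=T_\tau\#\mu$ be the push-forward of $\mu$. The \emph{anisotropy} is the first variation
$$\calA[v]:=\frac d{d\tau}\Big|_{\tau=0}\big(\beta F(T_\tau X,\mu_\tau)-\log J_\tau(X)\big).$$
It is linear in $v$.

\begin{lem}\label{transport}
Suppose that $|Dv|\le1$ and that $O$ contains the $10$-neighbourhood of $\supp v$. Then $|\calA[v]|\le C\int_O\mathsf e\,dA$. Moreover, for $|\tau|\le\frac14$ there is a field $E_\tau$ with $\dv E_\tau=\eta*T_\tau X-\mu_\tau$ and
$$\beta F_O(T_\tau X,E_\tau,\mu_\tau)-\log J_\tau\le\beta F_O(X,E_X,\mu)+\tau\calA[v]+C\tau^2\int_O\mathsf e\,dA.$$
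\end{lem}

\begin{proof}
Define $E^\sharp$ by $E^\sharp\circ T_\tau=DT_\tau\,E_X/\det DT_\tau$. Its divergence is $T_\tau\#(\eta*X-\mu)$. To restore the shape of the smeared particles, set for $z\in X$
\begin{gather*}
T_{z,s}(w)=w+\tau v(z)+s\tau(v(w)-v(z)),\\
\xi_z=\tau\int_0^1T_{z,s}\#\big[(v-v(z))\,\eta_{z,1}\big]\,ds.
\end{gather*}
The continuity equation gives $\dv\xi_z=\eta_{T_\tau z,1}-T_\tau\#\eta_{z,1}$. Hence $E_\tau=E^\sharp+\sum_z\xi_z$ has the required divergence. It agrees with $E_X$ outside the $10$-neighbourhood of $\supp v$.

The functions $(v-v(z))\eta_{z,1}$ are uniformly Lipschitz, so
\begin{gather*}
E_\tau\circ T_\tau=E_X+\tau\dot E+\bigO(\tau^2)\,\mathsf e^{1/2},\\
\dot E:=(Dv-\dv v)E_X+\sum_z(v-v(z))\,\eta_{z,1}=\bigO(\mathsf e^{1/2}).
\end{gather*}
We use this to expand $\int_O|E_\tau|^2dA=\int_O|E_\tau\circ T_\tau|^2\det DT_\tau\,dA$.

For the remaining terms, the bounds on $\nabla^jg_i$ show that the first two $\tau$-derivatives of $g_i(T_\tau z-T_\tau w)$ are bounded, and vanish when $|z-w|>3$. The first two derivatives of $\log\det DT_\tau$ are bounded too. Altogether,
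$$\beta F_O(T_\tau X,E_\tau,\mu_\tau)-\log J_\tau=\beta F_O(X,E_X,\mu)+\tau\calA'+\bigO\Big(\tau^2\int_O\mathsf e\,dA\Big),$$
where $\calA'$ depends on neither $\tau$ nor $O$, and $|\calA'|\le C\int_O\mathsf e\,dA$.

Now take $O=\C$. By \eqref{split}, the left side is at least $\beta F(T_\tau X,\mu_\tau)-\log J_\tau$ for both signs of $\tau$, with equality at $\tau=0$. Hence $\calA'=\calA[v]$.
\end{proof}

Suppose that $v$ is supported in the interior of the set where $\zeta_n$ is $C^1$, and put
$$q_v:=-g*\dv(\mu v)+\tfrac12\,v\cdot\nabla\zeta_n.$$
Direct differentiation gives
$$\sum_jv(z_j)\cdot\nabla_{z_j}\big(\beta F+\beta X(\zeta_n)\big)-X(\dv v)=\calA[v]+2\beta\,(X-\mu)(q_v).$$
Integrating by parts, we obtain \emph{Ward's identity}: for a locally Lipschitz function $W$ of the configuration,
\begin{equation}\label{ward}
\E\Big[W\cdot\big(\calA[v]+2\beta\,(X-\mu)(q_v)\big)\Big]=\E\sum_jv(z_j)\cdot\nabla_{z_j}W,
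\end{equation}
provided that all terms are integrable. In our applications integrability follows from Lemma \ref{global} below.

\section{The free energy of a square}\label{secfree}

Let $\Lambda$ be a square of side $r$. Throughout this section we assume that
\begin{equation}\label{slow}
C_0^{-1}\le\mu\le C_0\quad\text{and}\quad|\nabla\mu|\le C_0/r\quad\text{on }2\Lambda.
\end{equation}
For $X\subset\Lambda$, minimize $F_\Lambda(X,E,\mu)$ over the fields satisfying $\dv E=\eta*X-\mu$ at the points of $\Lambda$ at distance greater than $1$ from $\partial\Lambda$. The minimizer on $\Lambda$ is an orthogonal projection, so it is unique and depends measurably on $X$. Define
$$Z(\Lambda,\mu):=\int_{X\subset\Lambda}\exp\big(-\beta\min_EF_\Lambda(X,E,\mu)\big)\,dX,$$
where the number of points is free.

We begin by showing that a charge concentrated along the boundary of a square can be traded for a small change of density.

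\begin{lem}\label{absorb}
Let $\Lambda$ have side $\ell$, with $\ell$ large. Let $\varrho$ be supported within distance $3$ of $\partial\Lambda$, with $\|\varrho\|^2\le C_0\ell^{5/4}$. Then $\varrho=\tilde\varrho+\dv\xi$, where $\xi$ is supported in $2\Lambda$, and $\tilde\varrho$ is supported within distance $\sqrt\ell$ of $\partial\Lambda$, on whichever side we prescribe. Moreover,
$$|\tilde\varrho|\le C\ell^{-1/8},\qquad\|\xi\|^2\le C\ell^{7/4}\log^2\ell.$$
\end{lem}

\begin{proof}
Cut the $3$-neighbourhood of $\partial\Lambda$ into pieces of length about $\sqrt\ell$, and let $\varrho_i$ be the restrictions of $\varrho$. Let $\tilde\varrho_i$ be the constant density with the same integral as $\varrho_i$ on a nearby square of side $\sqrt\ell/2$, placed on the prescribed side.

Each piece meets $\bigO(\sqrt\ell)$ unit squares, so $|\int\varrho_i\,dA|\le C\ell^{1/4}\|\varrho_i\|\le C\ell^{7/8}$. Thus $|\tilde\varrho_i|\le C\ell^{-1/8}$. By the third bound of Lemma \ref{solve}, we have $\varrho_i-\tilde\varrho_i=\dv\xi_i$, where $\xi_i$ is supported in a square of side $\bigO(\sqrt\ell)$ and $\|\xi_i\|\le C\ell^{1/4}\log\ell\,\|\varrho_i\|$. These squares have bounded overlap, and we sum over $i$.
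\end{proof}

From now on, $a:=1/100$.

\begin{lem}\label{free}
There is a constant $\kappa=\kappa(\beta)$ such that, with
$$\ff(\rho):=\kappa\rho-(1-\tfrac\beta2)\,\rho\log\rho,$$
the following statements hold for all large $r$.

\smallskip
\noindent{\rm(a)} We have $\log Z(\Lambda,\mu)\le\int_\Lambda\ff(\mu)\,dA+Cr^{2-a}$.

\smallskip
\noindent{\rm(b)} Let $\varrho$ be supported within distance $3$ of $\partial\Lambda$, with $\|\varrho\|^2\le r^{5/4}$. Suppose that $N=\int_\Lambda\mu\,dA-\int\varrho\,dA$ is an integer. Then there is a random $N$-point configuration $X\subset\Lambda$ with a density $p$, together with random fields $E_1$ and $E_2$ supported in $\Lambda$ and $2\Lambda$ respectively, such that
\begin{gather}
\dv(E_1+E_2)=\eta*X-\mu\1_\Lambda+\varrho,\label{b1}\\
-\E\log p(X)-\beta\,\E F_\Lambda(X,E_1,\mu)\ge\int_\Lambda\ff(\mu)\,dA-Cr^{2-a},\label{b2}\\
\E\big(\|E_1\|^2+\|N_X\|^2\big)\le Cr^2,\qquad\E\|E_2\|^2\le Cr^{2-1/20}\log^2r.\label{b3}
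\end{gather}
Within distance $3$ of $\partial\Lambda$, the intensity of $X$ is at most $C$.
\end{lem}

\begin{proof}
\emph{Step 1: tiles.} Let $q$ be a square of large side $\ell$, and let $\rho\in[C_0^{-1},C_0]$ be a constant. We claim that
\begin{equation}\label{apriori}
|\log Z(q,\rho)|\le C\ell^2.
\end{equation}
The upper bound is \eqref{tail} with $T=0$. For the lower bound, use \eqref{jensen} and Lemma \ref{fill} with a constant density $\rho+\bigO(\ell^{-2})$ of integer mass. The error in the density is corrected by adding a linear field of norm $\bigO(1)$.

Now let $r^{1/15}\le\ell\le r^{1/5}$. Fill $\Lambda$ with tiles $q$ of side $\ell$, leaving uncovered only a band along $\partial\Lambda$ of width between $2\sqrt r$ and $3\sqrt r$. Let $\rho_q$ be the mean of $\mu$ over $q$. Let $\tilde\mu$ equal $\rho_q$ on each tile and $\mu$ elsewhere. Lemma \ref{solve}, applied on each tile, gives
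$$\mu-\tilde\mu=\dv\xi_0,\qquad\|\xi_0\|\le C\ell^2.$$
Also $|b_\mu-b_{\rho_q}|\le C\ell/r$ on $q$. Put $\Sigma=\sum_q\log Z(q,\rho_q)$, and note that $|\Sigma|\le Cr^2$.

\smallskip
\emph{Step 2: upper bound.} Let $E$ be the minimizing field for $X\subset\Lambda$. If $C_1$ is large, then by \eqref{tail} the configurations with $H_\Lambda(X,E)+\#X>C_1r^2$ contribute at most $e^\Sigma$ to $Z(\Lambda,\mu)$. For the other configurations, $E+\xi_0$ competes in the minimum for every tile, and
$$F_\Lambda(X,E,\mu)\ge\sum_qF_q(X,E+\xi_0,\rho_q)-Cr\ell^2-C\,\#\Big(X\setminus\bigcup q\Big).$$
The band has area $\bigO(r^{3/2})$, so integration gives
\begin{equation}\label{upper}
\log Z(\Lambda,\mu)\le\Sigma+Cr^{3/2}.
\end{equation}

\smallskip
\emph{Step 3: screening a tile.} Fix a tile $q$, and write $E_q$ for the minimizing field of $X_q\subset q$. By \eqref{tail} and \eqref{apriori}, at least half of $Z(q,\rho_q)$ comes from configurations with
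$$H_q(X_q,E_q)+\#X_q\le C_1\ell^2.$$
For an integer $t\in[\ell^{3/4},2\ell^{3/4}]$, let $q_t$ be the concentric square of side $\ell-2t$. By \eqref{count}, each such configuration has a $t$ for which the integral of $|E_q|^2+N_{X_q}^2$ over the $3$-neighbourhood of $\partial q_t$ is at most $C\ell^{5/4}$.

By the pigeonhole principle, one value of $t$ serves for a set of configurations carrying a fraction at least $1/\ell$ of $Z(q,\rho_q)$. Fix that $t$, and put $q'=q_t$. Sample $X_q$ from that set with density $p_q$ proportional to $e^{-\beta F_q(X_q,E_q,\rho_q)}$, independently for different tiles. Then
\begin{equation}\label{tileent}
-\E\log p_q(X_q)-\beta\,\E F_q(X_q,E_q,\rho_q)\ge\log Z(q,\rho_q)-\log\ell.
\end{equation}

We keep $X_q'=X_q\cap q'$ and discard the other points. By the Cauchy--Schwarz inequality, at most $C|q\setminus q'|^{1/2}\|N_{X_q}\|\le C\ell^{15/8}$ points are discarded.

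Let $\theta_q$ be a cut-off function with bounded gradient which vanishes outside $q'$ and within distance $1$ of $\partial q'$, and equals $1$ at the points of $q'$ at distance at least $2$ from $\partial q'$. Then
\begin{gather*}
\eta*X_q'-\rho_q\1_{q'}=\dv(\theta_qE_q)+\varrho_q,\\
\varrho_q:=(1-\theta_q)(\eta*X_q'-\rho_q\1_{q'})-\nabla\theta_q\cdot E_q.
\end{gather*}
By the choice of $t$, we have $\|\varrho_q\|^2\le C\ell^{5/4}$. Lemma \ref{absorb} supplies $\tilde\varrho_q$, supported in $q\setminus q'$.

\smallskip
\emph{Step 4: filling the corridors.} Apply Lemma \ref{absorb} also to $\varrho$, with $\tilde\varrho$ supported in the band. On the set $K=\Lambda\setminus\bigcup q'$, define
$$\varpi=\tilde\mu\1_K-\sum_q\tilde\varrho_q-\tilde\varrho.$$
For large $r$ this density is non-negative and bounded. Its mass is the integer $m=N-\sum_q\#X_q'$, and $m\le C|K|\le Cr^2\ell^{-1/4}$. Given the $X_q$, sample $X_0$ from Lemma \ref{fill}, and set
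$$X=X_0\cup\bigcup_qX_q',\qquad E_1=\sum_q\theta_qE_q.$$
Then $\eta*X-\mu\1_\Lambda+\varrho=\dv E_1+\nu$, where
$$\nu=(\eta*X_0-\varpi)+\sum_q(\varrho_q-\tilde\varrho_q)+(\varrho-\tilde\varrho)+(\tilde\mu-\mu).$$
The expected energies of the four terms are at most constant multiples of
$$r^2\ell^{-1/4}\log r,\qquad r^2\ell^{-1/4}\log^2r,\qquad r^{7/4}\log^2r,\qquad\ell^4.$$
Lemma \ref{solve} therefore yields a field $E_2$ satisfying \eqref{b1}, with
\begin{equation}\label{e2}
\E\|E_2\|^2\le Cr^2\ell^{-1/4}\log^2r.
\end{equation}

The points $X_0$ have bounded intensity and bounded pair intensity, and at most $C\ell^{5/4}$ points of each $X_q'$ lie within distance $2$ of $K$. So the pairs involving $X_0$ have expected $g_2$-energy $\bigO(r^2\ell^{-1/4})$. This gives the first bound in \eqref{b3}. Accounting also for the terms $b_{\rho_q}$ of the discarded points, we get
$$\E F_\Lambda(X,E_1,\mu)\le\sum_q\E F_q(X_q,E_q,\rho_q)+Cr^2\ell^{-1/8}.$$

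Let $\bar p$ be the joint density of $X$ and the discarded points. Then $\bar p\le C^m\prod_qp_q(X_q)$. The discarded points lie in $K$, so Jensen's inequality gives $\E\log(p/\bar p)\le|K|$. Combining these estimates with \eqref{tileent}, we obtain
\begin{equation}\label{lower}
-\E\log p(X)-\beta\,\E F_\Lambda(X,E_1,\mu)\ge\Sigma-Cr^2\ell^{-1/8}.
\end{equation}

\smallskip
\emph{Step 5: the thermodynamic limit.} Put $y_\ell(\rho)=|q|^{-1}\log Z(q,\rho)$. When $N=\rho|\Lambda|$ is an integer, let $Z^*(\Lambda,\rho)$ be the integral of $e^{-\beta F(X,\rho\1_\Lambda)}$ over the $N$-point configurations in $\Lambda$.

We have $b_{\rho\1_\Lambda}\le b_\rho$, with equality in $\Lambda$ except within distance $1$ of $\partial\Lambda$. Hence $Z^*\le Z$. A lower bound for $Z^*$ follows from \eqref{jensen}, \eqref{split}, \eqref{e2} and \eqref{lower} with $\varrho=0$. Together with \eqref{upper}, this shows that
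$$|\Lambda|^{-1}\log Z^*(\Lambda,\rho)=y_\ell(\rho)+\bigO(\ell^{-1/8}\log\ell),\qquad\ell^5\le r\le\ell^{15}.$$
Taking $r$ close to $\ell^{11}$, we find $|y_\ell-y_{\ell'}|\le C\ell^{-1/8}\log\ell$ for $\ell\le\ell'\le\ell^2$. Summing along $\ell,\ell^2,\ell^4,\dots$, we see that $y_\ell(\rho)$ has a limit $\ff(\rho)$, and
$$|y_\ell(\rho)-\ff(\rho)|\le C\ell^{-1/8}\log\ell$$
uniformly for $\rho\in[C_0^{-1},C_0]$. The number $\ff(\rho)$ is also the limit of $|\Lambda|^{-1}\log Z^*(\Lambda,\rho)$. A dilation gives
$$Z^*(\Lambda,\rho)=\rho^{(\beta/2-1)N}Z^*(\sqrt\rho\,\Lambda,1),$$
so $\ff$ has the stated form, with $\kappa=\ff(1)$.

Finally take $\ell=r^{1/5}$. Then $\Sigma=\int_\Lambda\ff(\mu)\,dA+\bigO(r^{2-1/40}\log r)$, and the lemma follows from \eqref{upper}, \eqref{e2} and \eqref{lower}.
\end{proof}

\section{Local equilibrium}\label{secloc}

We return to the rescaled ensemble. Put $R=\eps\sqrt n$ and $M=\delta\sqrt n$, so that $1\le R\le M$. We keep the names $\Omega$ and $x_0$ for the rescaled objects. Thus
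$$u_y=\eta_{y,R}-\eta_{x_0,M},\qquad h(y)=(X-\mu)(f_y),\qquad f_y:=-g*u_y.$$
Uniformly in $y\in\overline\Omega$,
\begin{equation}\label{fy}
|\nabla^jf_y(z)|\le C\big((1+|z-y|)^{-j}+M^{-j}\big)\quad(j=1,2),\qquad\|\nabla f_y\|^2\le C\log n.
\end{equation}
Since $f_y-f_y*\eta=-g_1*u_y$, we also have, for every configuration $X$,
\begin{equation}\label{fy2}
X(|f_y-f_y*\eta|)\le C\|N_X\|.
\end{equation}

A \emph{tilt} is a positive $C^1$-function $W$ on $C(\overline\Omega)$ whose derivative satisfies
$$|DW(\varphi)[\chi]|\le B\,W(\varphi)\,\|\chi\|_\infty.$$
Thus $\log W$ is Lipschitz in the supremum norm. Let $\Prob_W$ be the probability measure proportional to $W(h)\,d\Prob_n$, with expectation $\E_W$. All constants below may depend on $B$, but not otherwise on $W$, and $n$ is assumed large.

\begin{lem}\label{global}
There is $c>0$ such that $\E_W\exp\big(c\int\mathsf e\,dA+c\,X(\zeta_n)\big)\le e^{Cn}$.
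\end{lem}

\begin{proof}
Write $H=H_\C(X,E_X)$. Then $|F-H|\le Cn$, and $\int\mathsf e\,dA\le C(H+n)$ by \eqref{count}. By \eqref{fy} and \eqref{fy2},
$$|h(y)|\le\Big|\int\nabla f_y\cdot E_X\,dA\Big|+C\|N_X\|\le C\Big(\log n\int\mathsf e\,dA\Big)^{1/2}.$$
Hence $|\log W(h)-\log W(0)|\le\frac\beta2H+Cn$.

By \eqref{jensen} and Lemma \ref{fill} with $\varpi=\mu$, the integral of $W(h)e^{-\beta F-\beta X(\zeta_n)}$ over $n$-point configurations is at least $W(0)e^{-Cn}$. The growth of $Q$ gives $\int e^{-\beta\zeta_n/2}dA\le Cn$, so the integral of $e^{-\beta X(\zeta_n)/2}$ is at most $(Cn)^n/n!\le e^{Cn}$. It follows that $\E_W\exp(\frac\beta2H+\frac\beta2X(\zeta_n))\le e^{Cn}$.
\end{proof}

Call a square $\Lambda$ \emph{admissible} if its side $r$ lies in $[1,10M]$ and its center is within distance $10M$ of $\Omega$. On $8\Lambda$ we then have $\zeta_n=0$, and $\mu$ obeys the bounds in \eqref{slow}.

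For an integer $t\in[0,r]$, let $\Lambda_t$ be the concentric square of side $2r+t$. Let $\calG_t$ be the event that
$$\int_{8\Lambda}\mathsf e\,dA\le r^{2+a}$$
and that the integral of $\mathsf e$ over the $3$-neighbourhood of $\partial\Lambda_t$ is at most $20r^{1+a}$. These neighbourhoods overlap at most $13$ times. So the displayed bound implies that some $\calG_t$ occurs.

The next lemma is the key estimate. Its bound does not involve the tilt.

\begin{lem}\label{key}
Let $\Lambda$ be admissible, with $r$ large. At every configuration $X\in\calG_t$, the conditional density under $\Prob_W$ of $X\cap\Lambda_t$, given $X\setminus\Lambda_t$, is at most
$$\exp\Big(-\beta F_{\Lambda_t}(X,E_X,\mu)-\int_{\Lambda_t}\ff(\mu)\,dA+Cr^{2-a}\Big).$$
\end{lem}

\begin{proof}
Fix $X\in\calG_t$, and write $O=\C\setminus\Lambda_t$, $X^o=X\cap O$ and $X^i=X\cap\Lambda_t$. We abbreviate $W(h)$ to $W(X)$. The conditional density is $W(X)e^{-\beta F(X,\mu)}/\mathcal Z$, where
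$$\mathcal Z=\int W(X^o\cup X')\,e^{-\beta F(X^o\cup X',\mu)}\,dX'$$
and $X'$ ranges over the configurations in $\Lambda_t$ with $\#X'=\#X^i$. Since $g_2\ge0$,
$$F(X,\mu)\ge F_O(X,E_X,\mu)+F_{\Lambda_t}(X,E_X,\mu).$$
It therefore suffices to prove that
\begin{equation}\label{goal}
\log\mathcal Z\ge\log W(X)-\beta F_O(X,E_X,\mu)+\int_{\Lambda_t}\ff(\mu)\,dA-Cr^{2-a}.
\end{equation}

Let $\theta$ be a cut-off function with bounded gradient which vanishes within distance $1$ of $\Lambda_t$ and equals $1$ at distance at least $2$ from $\Lambda_t$. Then
\begin{gather*}
\eta*X^o-\mu\1_O=\dv(\theta E_X)+\varrho,\\
\varrho:=(1-\theta)(\eta*X^o-\mu\1_O)-\nabla\theta\cdot E_X.
\end{gather*}
On $\calG_t$ we have $\|\varrho\|^2\le Cr^{1+a}\le r^{5/4}$. Since $\dv(\theta E_X)$ has integral zero, $\int_{\Lambda_t}\mu\,dA-\int\varrho\,dA=\#X^i$.

Let $X',E_1,E_2$ be the random objects given by Lemma \ref{free}(b) for the square $\Lambda_t$. The field $E'=\theta E_X+E_1+E_2$ has divergence $\eta*(X^o\cup X')-\mu$. The supports of $\theta E_X$ and $E_1$ are disjoint, and $E_2$ is supported in $8\Lambda$. Hence
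$$\|E'\|^2\le\int_O|E_X|^2\,dA+\|E_1\|^2+2\|E_2\|\big(r^{1+a/2}+\|E_1\|\big)+\|E_2\|^2.$$
By \eqref{b3}, the terms containing $E_2$ have expectation $\bigO(r^{2-a})$. The expected $g_2$-interaction between $X^o$ and $X'$ is $\bigO(r^{1+a})$, because $X'$ has bounded intensity near $\partial\Lambda_t$. So by \eqref{split},
\begin{equation}\label{ener}
\E F(X^o\cup X',\mu)\le F_O(X,E_X,\mu)+\E F_{\Lambda_t}(X',E_1,\mu)+Cr^{2-a}.
\end{equation}

It remains to compare the tilts. We have $\eta*(X^i-X')=\dv\xi$, where $\xi=E_X-E'$ is supported in $8\Lambda$. By \eqref{fy}, the integral of $|\nabla f_y|^2$ over $8\Lambda$ is at most $C\log r$ for every $y$. Using \eqref{fy2}, we get
$$\sup_y|X^i(f_y)-X'(f_y)|\le C\sqrt{\log r}\,\|\xi\|+C\|N_{X^i}\|+C\|N_{X'}\|.$$
The left side is the change of $h$ in the supremum norm. By \eqref{b3} and the definition of $\calG_t$, the right side has expectation $\bigO(r^{1+a})$. Thus
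$$\E\log W(X^o\cup X')\ge\log W(X)-Cr^{1+a}.$$
Now \eqref{goal} follows from \eqref{jensen}, \eqref{b2} and \eqref{ener}.
\end{proof}

\begin{lem}\label{local}
Let $\Lambda$ be a square of any side $r\ge1$, with center within distance $10M$ of $\Omega$. Then
$$\Prob_W\Big(\int_\Lambda\mathsf e\,dA>T\Big)\le Ce^{-cT}\qquad\text{for all }T\ge Cr^2.$$
\end{lem}

\begin{proof}
Keep the center fixed, and let $P(r)$ be the probability that $\int_\Lambda\mathsf e\,dA>C_1r^2$. Let $\Lambda$ be admissible and $r$ large. On this event, \eqref{count} gives
$$H_{\Lambda_t}(X,E_X)+\#(X\cap\Lambda_t)\ge cC_1r^2$$
for every $t$. By Lemma \ref{key} and \eqref{tail}, its intersection with $\calG_t$ has probability at most $e^{-c\beta C_1r^2+Cr^2}$, where $c$ and $C$ do not depend on $C_1$. Choosing $C_1$ large and summing over $t$, we get
$$P(r)\le e^{-r^2}+\Prob_W\Big(\int_{8\Lambda}\mathsf e\,dA>r^{2+a}\Big).$$

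Take $r_0$ so large that also $r_0^a\ge64C_1$, and let $r\ge r_0$. If $8r\le10M$, the last probability is at most $P(8r)$. Otherwise it is at most $e^{-r^2}$, by Lemma \ref{global}. Iterating, we obtain $P(r)\le3e^{-r^2}$ for $r_0\le r\le10M$.

For $T\le C_1(10M)^2$, apply this to the concentric square of side $(T/C_1)^{1/2}$. For larger $T$ of order $n$, use the square of side $10M$. For $T\ge Cn$, use Lemma \ref{global}.
\end{proof}

\begin{lem}\label{aniso}
Let $v$ be a smooth vector field supported in an admissible square $\Lambda$ of side $r$, with $|\nabla^jv|\le r^{1-j}$ for $j=0,1,2$. Then
$$\E_W\Big|\calA[v]+(1-\tfrac\beta2)\int\dv v\,d\mu\Big|\le Cr^{2-a/2}.$$
\end{lem}

\begin{proof}
Write $\calA_0$ for the expression inside the absolute value. For bounded $r$ the claim follows from Lemmas \ref{transport} and \ref{local}, so let $r$ be large.

Let $\calG$ be the event $\int_{8\Lambda}\mathsf e\,dA\le C_2r^2$, with $C_2$ a large constant. The same two lemmas give $\E_W[|\calA_0|\1_{\calG^c}]\le C$. Also $\calG\subset\bigcup_t\calG_t$.

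Let $\tau=\pm r^{-a/2}$. On $\calG$, Lemma \ref{transport} with $O=\Lambda_t$ gives
$$e^{-\beta F_{\Lambda_t}(X,E_X,\mu)-\tau\calA[v]}\le e^{-\beta F_{\Lambda_t}(T_\tau X,E_\tau,\mu_\tau)}\,J_\tau(X)\,e^{C\tau^2r^2}.$$
The field $E_\tau$ competes in the minimum defining $Z(\Lambda_t,\mu_\tau)$, and $J_\tau$ is the Jacobian of $X\mapsto T_\tau X$. By Lemma \ref{key},
$$\E_W\big[e^{-\tau\calA[v]}\1_{\calG\cap\calG_t}\big]\le Z(\Lambda_t,\mu_\tau)\exp\Big(-\int_{\Lambda_t}\ff(\mu)\,dA+Cr^{2-a}\Big).$$

The density $\mu_\tau$ satisfies \eqref{slow} with a larger constant, so Lemma \ref{free}(a) applies to it. The form of $\ff$ gives
\begin{align*}
\int_{\Lambda_t}\big(\ff(\mu_\tau)-\ff(\mu)\big)\,dA&=(1-\tfrac\beta2)\int\log\det DT_\tau\,d\mu\\
&=\tau(1-\tfrac\beta2)\int\dv v\,d\mu+\bigO(\tau^2r^2).
\end{align*}
Summing over $t$ and over the two signs of $\tau$, we find that $\E_W\exp(|\tau\calA_0|\1_\calG)\le e^{Cr^{2-a}}$. Jensen's inequality now gives $\E_W[|\calA_0|\1_\calG]\le Cr^{2-a/2}$.
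\end{proof}

\section{Comparison with the Gaussian field}\label{seccomp}

We now show that $h$ satisfies the Gaussian integration by parts formula up to a bounded error.

\begin{lem}\label{ibp}
For every tilt $W$ and every $x\in\overline\Omega$,
$$\Big|\E\big[(h(x)-\mathsf m(x))\,W(h)\big]-\E\big[DW(h)[\mathsf C(x,\cdot)]\big]\Big|\le CR^{-a/2}\,\E\,W(h).$$
\end{lem}

\begin{proof}
We first decompose $u_x$ into scales. Pass from $\eta_{x,R}$ to $\eta_{x,M}$ by doubling the radius, with a smaller last step if necessary. Then move the center from $x$ to $x_0$ inside $\overline\Omega$, in a bounded number of steps of length at most $M$.

This writes $u_x$ as a sum of terms $u=\dv w$. Each $w$ is a smooth field supported in a square $\Lambda$, centered in $\overline\Omega$, of some side $r\le4M$, and
$$|\nabla^jw|\le Cr^{-1-j},\qquad j=0,1,2.$$
The sum of $r^{-a/2}$ over all terms is $\bigO(R^{-a/2})$.

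Fix one term, and apply Ward's identity \eqref{ward} with $v=w/\mu$. Then $q_v=-g*u$, so $(X-\mu)(q_v)=\int U_nu\,dA$. By the chain rule,
$$\sum_jv(z_j)\cdot\nabla_{z_j}W(h)=DW(h)\big[y\mapsto X(v\cdot\nabla f_y)\big].$$
Since $\int w\cdot\nabla f_y\,dA=\calE(u,u_y)$, we can write
$$X(v\cdot\nabla f_y)=\calE(u,u_y)+\mathrm{Err}(y),\qquad\mathrm{Err}(y):=(X-\mu)(v\cdot\nabla f_y).$$

We next estimate the error uniformly in $y$. By \eqref{fy}, the gradient of $v\cdot\nabla f_y$ is at most $Cr^{-1}\omega_y$, where $\omega_y(z)=(1+|z-y|)^{-2}+r^{-2}$. Writing $X-\mu=\dv E_X+(X-\eta*X)$, we get
$$|\mathrm{Err}(y)|\le\frac Cr\int_{2\Lambda}\omega_y\,\mathsf e^{1/2}\,dA.$$
Cover $2\Lambda$ by $\bigO(r)$ squares $q$ of side $\sqrt r$. Then $\sum_q\|\omega_y\|_{L^2(q)}\le C$ uniformly in $y$. Lemma \ref{local} and a union bound give $\E_W\max_q\int_q\mathsf e\,dA\le Cr$. Hence
$$\E_W\sup_y|\mathrm{Err}(y)|\le Cr^{-1/2}.$$

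Finally, Lemma \ref{aniso} applies to a constant multiple of $r^2v$, and
$$\int\dv v\,d\mu=-\int w\cdot\nabla\log\mu\,dA=\int u\log\mu\,dA.$$
Inserting these estimates in \eqref{ward}, we obtain
\begin{multline*}
\E\Big[W(h)\Big(2\beta\int U_nu\,dA-(1-\tfrac\beta2)\int u\log\mu\,dA\Big)\Big]\\
=\E\big[DW(h)[y\mapsto\calE(u,u_y)]\big]+\bigO(r^{-a/2})\,\E\,W(h).
\end{multline*}
Summing over the terms $u$ and dividing by $2\beta$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{comp}]
Take $\Gamma$ independent of the gas, put $\Psi=\psi\circ L$, and interpolate:
$$h_\theta=\mathsf m+(h-\mathsf m)\cos\theta+(\Gamma-\mathsf m)\sin\theta,\qquad0\le\theta\le\pi/2.$$
Define
$$p_{i,x}(\varphi)=e^{\lambda_i\varphi(x)-L_i(\varphi)},\qquad W_{i,x}=(\partial_i\psi\circ L)\,p_{i,x}.$$
Note that $\int p_{i,x}\,d\nu_i(x)=1$. By Lemma \ref{global} we may differentiate under the expectation, and
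\begin{multline}\label{deriv}
\frac d{d\theta}\E\,\Psi(h_\theta)=\sum_i\lambda_i\int\Big(\cos\theta\ \E\big[(\Gamma-\mathsf m)(x)\,W_{i,x}(h_\theta)\big]\\
-\sin\theta\ \E\big[(h-\mathsf m)(x)\,W_{i,x}(h_\theta)\big]\Big)\,d\nu_i(x).
\end{multline}
By Gaussian integration by parts, the first expectation equals $\sin\theta\cdot\mathcal D$, where
$$\mathcal D=\E\big[DW_{i,x}(h_\theta)[\mathsf C(x,\cdot)]\big].$$

For the second expectation, write
$$W_{i,x}=\big((\partial_i\psi+2B\psi)\circ L\big)\,p_{i,x}-2B\,\Psi\,p_{i,x}.$$
Both terms on the right lie between $B\Psi p_{i,x}$ and $3B\Psi p_{i,x}$. Their logarithms are Lipschitz in the supremum norm, with a constant depending only on $B$ and $k$. So for fixed $\Gamma$ both are tilts as functions of $h$. By Lemma \ref{ibp}, the second expectation equals
$$\cos\theta\cdot\mathcal D+\bigO(R^{-a/2})\,\E\big[\Psi(h_\theta)\,p_{i,x}(h_\theta)\big].$$

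The terms containing $\mathcal D$ cancel in \eqref{deriv}. After integration in $x$, we are left with
$$\Big|\frac d{d\theta}\E\,\Psi(h_\theta)\Big|\le CR^{-a/2}\,\E\,\Psi(h_\theta).$$
Since $h_0=h$, $h_{\pi/2}=\Gamma$ and $a/2=1/200$, the theorem follows.
\end{proof}

\begin{rem}\label{gg}
Let $\Gamma'$ be another continuous Gaussian field, whose mean and covariance differ from those of $\Gamma$ by uniformly bounded functions. The same interpolation, with the bound $|DW_{i,x}[\chi]|\le C\Psi p_{i,x}\|\chi\|_\infty$, gives $|\log\E\Psi(\Gamma)-\log\E\Psi(\Gamma')|\le C$. A bounded change of the mean is harmless because $\log\Psi$ is Lipschitz.
\end{rem}

\section{Freezing and the maximum}\label{secmax}

From here on we use the original, macroscopic coordinates, and we take $\eps=n^{-1/2}$.

We need one fact about Gaussian fields. Let $k=(\eta*\eta)/(\eta*\eta)(0)$. This is a smooth, non-negative, positive definite function with compact support. Let $\Xi_t$ be the centered Gaussian field on $\C$ with covariance $\int_1^{e^t}k(s(x-y))\,ds/s$, and put $M_t^\gamma=e^{\gamma\Xi_t-\gamma^2t/2}\,dA$.

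\begin{thm}[\cite{K}; \cite{DRSV1,DRSV2}; \cite{MRV}]\label{gmc}
As $t\to\infty$, each of the random measures
$$M_t^\gamma\quad(0<\gamma<2),\qquad t^{1/2}M_t^2,\qquad t^{3\gamma/4}e^{(\gamma-2)^2t/2}M_t^\gamma\quad(\gamma>2)$$
converges in law to a random Radon measure which almost surely charges every non-empty open set.
\end{thm}

\begin{proof}[Proof of Theorem \ref{freeze}]
Let $t=\frac12\log n$, $\lambda=\gamma\sqrt{2\beta}$ and $\Gamma'=\Xi_t/\sqrt{2\beta}$. Put $L(\varphi)=\log\int_Ve^{\lambda\varphi}\,dA$. By Theorem \ref{gmc}, the sequence $L(\Gamma')-a_n(\gamma)$ is tight.

On $\overline\Omega$, the fields $\Gamma$ and $\Gamma'$ have bounded means, and both have covariance
$$\frac1{2\beta}\log\frac1{|x-y|+\eps}+\bigO(1).$$
We apply Theorem \ref{comp} and Remark \ref{gg} to the functions
$$\psi_\pm(s)=\big(1+e^{T\mp(s-a_n(\gamma))}\big)^{-1},$$
which satisfy the hypothesis with $B=\max\{2,\lambda\}$, whatever $T$ and $n$ are. This gives
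$$\Prob_n\big(\pm(L(h)-a_n(\gamma))\ge T\big)\le2\,\E\,\psi_\pm(L(h))\le C\,\E\,\psi_\pm(L(\Gamma')).$$
The right side tends to $0$ as $T\to\infty$, uniformly in $n$. Thus
\begin{equation}\label{smoothed}
\log\int_Ve^{\lambda h}\,dA=a_n(\gamma)+\OP(1).
\end{equation}

It remains to remove the smoothing. The function $\sum_j\log|z-z_j|$ is subharmonic and $\sigma$ has bounded density, so $U_n-\bar U_n\le h+C$ on $\overline\Omega$. Combining this with Jensen's inequality, we get
\begin{equation}\label{sandwich}
c\,e^{\lambda(U_n(x)-\bar U_n)}\le e^{\lambda h(x)}\le\int e^{\lambda(U_n-\bar U_n)}\,\eta_{x,\eps}\,dA.
\end{equation}
If $V'$ is a disc with $\overline{V'}\subset V$, then for large $n$
$$\int_{V'}e^{\lambda h}\,dA\le\int_Ve^{\lambda(U_n-\bar U_n)}\,dA\le C\int_Ve^{\lambda h}\,dA.$$
The theorem follows from \eqref{smoothed}, applied to $V'$ and to $V$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maxthm}]
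Write $\mathcal M=\max_{\overline V}U_n-\bar U_n$ and $I(\lambda,V)=\int_Ve^{\lambda(U_n-\bar U_n)}dA$. Choose an open set $V''\supset\overline V$ whose closure lies in $\Omega$. By \eqref{sandwich} and the bound $\eta_{x,\eps}\le Cn$,
$$\frac{I(2\lambda,V)}{I(\lambda,V)}\le e^{\lambda\mathcal M}\le Cn\,I(\lambda,V'').$$
Take $\lambda=3\sqrt{2\beta}$. Since
$$a_n(6)-a_n(3)=\log n+a_n(3)=\lambda m_n,$$
Theorem \ref{freeze} shows that the logarithms of the two outer expressions are $\lambda m_n+\OP(1)$.
\end{proof}

\section{The mean level and outposts}\label{secout}

Assume now that the droplet is regular. Let
$$G(z,w)=\log\bigg|\frac{1-\phi_1(z)\overline{\phi_1(w)}}{\phi_1(z)-\phi_1(w)}\bigg|$$
be the Green function of $\Ext C_1$, extended by zero to $w\notin\Ext C_1$. In particular, $G(\infty,w)=\log|\phi_1(w)|$ on $\Ext C_1$.

Let $d$ denote the distance to $S$. The function $\zeta$ is $C^1$ near $S$ and smooth up to $\partial S$ from the outside. Hence $\zeta=2\Delta Q\cdot d^2+\bigO(d^3)$. Fix a thin open neighbourhood $\calN$ of $S$ on which $\zeta$ is comparable to $d^2$. In the presence of the outpost, take $\overline\calN$ disjoint from $\overline\calR$. The function
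$$\tilde U_n(z):=U_n(z)+\sum_{z_j\notin\calN}G(z,z_j)$$
is harmonic on $\Ext C_1\setminus\overline\calN$, including at infinity, where $U_n$ vanishes. By Lemma \ref{global},
\begin{equation}\label{zsum}
\E\sum_j\zeta(z_j)\le C.
\end{equation}

\begin{lem}\label{level}
For every compact subset $K$ of $(\Ext C_1\cup\{\infty\})\setminus\overline\calN$, we have $\E\sup_K|\tilde U_n-\bar U_n|\le C$.
\end{lem}

\begin{proof}
By harmonicity, it suffices to bound $\E|\tilde U_n(z)-\bar U_n|$ locally uniformly in $z$.

Let $\partial_\nu$ be the normal derivative out of $S$. Solve the Neumann problem
$$\dv\nabla p=\eta_{x_0,\delta}\quad\text{in }S,\qquad\partial_\nu p=\tfrac12\,\partial_\nu G(z,\cdot)\quad\text{on }\partial S,$$
where the derivative of $G$ is taken from outside $S$. The problem is solvable because $S$ is connected and both data have total mass $\pi$. Extend $v=\nabla p/\Delta Q$ to a smooth field supported in $\calN$. If $\omega_z$ is harmonic measure for $\Ext C_1$, then
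$$\dv(v\sigma)=\eta_{x_0,\delta}\,dA-\omega_z.$$
On $\calN$, Taylor's formula at $\partial S$ gives
$$\tfrac12\,v\cdot\nabla\zeta=G(z,\cdot)+\bigO(d^2)=G(z,\cdot)+\bigO(\zeta).$$

Consider the Lipschitz function $q=-g*\dv(v\sigma)+\frac12v\cdot\nabla\zeta$ and the linear statistic $\mathcal Y=\sum_jq(z_j)-n\int q\,d\sigma$. By the Poisson--Jensen formula, $\int U_n\,d\omega_z=U_n(z)+\sum_jG(z,z_j)$. Therefore
$$\mathcal Y=\bar U_n-\tilde U_n(z)+\bigO\Big(\sum_j\zeta(z_j)\Big).$$

In macroscopic coordinates, Ward's identity \eqref{ward} reads
$$\E\big[W\cdot(\calA[v]+2\beta n\mathcal Y)\big]=\E\sum_jv(z_j)\cdot\nabla_{z_j}W.$$
Take $W=\mathcal Y/\sqrt{1+\mathcal Y^2}$. Then $|W|\le1$ and $\mathcal YW\ge|\mathcal Y|-1$, and the right side is $\bigO(n)$. Also $\E|\calA[v]|\le Cn$, by Lemmas \ref{transport} and \ref{global}. Hence $\E|\mathcal Y|\le C$, and \eqref{zsum} finishes the proof.
\end{proof}

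\begin{proof}[Proof of Theorem \ref{reg}]
Lemma \ref{level} at infinity gives
\begin{equation}\label{levelsum}
\bar U_n=\sum_{z_j\notin\calN}G(\infty,z_j)+\OP(1).
\end{equation}
Outside any neighbourhood of $S^*$ we have $1+G(\infty,\cdot)\le C\zeta$, by the lower semicontinuity and growth of $Q$. If $S^*=S$, the sum is therefore tight by \eqref{zsum}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{outthm}]
The same argument shows that changing the ring $\calR$ changes $Y_n$ by $\OP(1)$, and that
\begin{equation}\label{ubar}
Y_n\log s_1+\OP(1)\le\bar U_n\le Y_n\log s_2+\OP(1).
\end{equation}
We may take $s_1$ and $s_2$ as close to $r_2/r_1$ as we like. In view of Theorem \ref{maxthm}, it remains to prove the assertions about $Y_n$.

Let $X=\{z_j\}_1^n$. Given $X'=\{z_2,\dots,z_n\}$, the point $z_1$ has density proportional to
$$I(X',z):=\exp\Big(2\beta\sum_{w\in X'}\log|z-w|-2\beta n\int\log|z-w|\,d\sigma(w)-\beta n\zeta(z)\Big).$$
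Write $I_O(X')=\int_OI(X',z)\,dA(z)$ and $\alpha_n=a_n(\sqrt{2\beta})$. Then $\alpha_n=\frac\beta2\log n$ for $\beta<2$, and $\alpha_n\ge\frac34\log n$ for $\beta\ge2$ and $n$ large.

Let $\calG$ be the event that each of the quantities
\begin{gather*}
\sup_\calR|\tilde U_n-\bar U_n|,\qquad\bar U_n-Y_n\log s_2,\\
\alpha_n-\log\int_Ve^{2\beta(U_n-\bar U_n)}dA,\qquad\log\int_Ve^{2\beta h}dA-\alpha_n
\end{gather*}
is at most $T$. By Lemma \ref{level}, \eqref{ubar}, Theorem \ref{freeze} and \eqref{smoothed}, the probability of $\calG$ is as close to $1$ as we wish when $T$ is large, uniformly for large $n$.

\smallskip
\emph{Upper bound.} Put $\Sigma(X',z)=\sum_{w\in X'\cap\calR}G(z,w)$. The function $G(z,w)+\log|z-w|$ is bounded on $\calR\times\calR$, and $\log|z-w|$ is bounded on $V\times\calR$. So on $\calG$, for every particle $w\in\calR$, the configuration $X'=X\setminus\{w\}$ satisfies
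\begin{equation}\label{ratio}
I(X',z)\le C_T\,e^{-\alpha_n-2\beta\Sigma(X',z)-\beta n\zeta(z)}\,I_V(X'),\qquad z\in\calR.
\end{equation}
This is a condition on $X'$ alone. Moreover $\int_\calR e^{-\beta n\zeta}dA\le Cn^{-1/2}$, since $\zeta$ grows quadratically away from $C_2$. Conditioning on $X'$, and summing over the $n$ choices of the removed particle, we obtain
\begin{multline*}
\Prob_n\big(\calG,\ \text{some particle }w\in\calR\text{ has }\Sigma(X\setminus\{w\},w)\ge t\big)\\
\le C_T\,n^{1/2}e^{-\alpha_n-2\beta t}.
\end{multline*}

For $\beta>1$, the choice $t=0$ shows that $\Prob_n(Y_n\ge1)\to0$. For $\beta=1$, the bound is $C_Te^{-2t}$. Since $G\ge c>0$ on $\calR\times\calR$, this shows that $Y_n$ is tight.

For $\beta<1$, we conclude that with probability tending to $1$,
$$\sum_{w\ne w'\in X\cap\calR}G(w,w')\le Y_n\Big(\frac{1-\beta}{4\beta}\log n+\sqrt{\log n}\Big).$$
The least Green energy of a probability measure on $\overline\calR$ is $\log s_1$. Indeed, the measure $\frac1{2\pi}d\arg\phi_1$ on $\{|\phi_1|=s_1\}$ has the constant Green potential $\log s_1$ on $\overline\calR$. By lower semicontinuity of the energy, the left side is thus at least $Y_n^2(\log s_1-o(1))$ as $Y_n\to\infty$. This gives the required upper bound on $Y_n/\log n$.

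\smallskip
\emph{Lower bound for $\beta<1$.} For $s>1$, the mean of $\log|z-w|$ over the curve $\{|\phi_1(z)|=s\}$, with respect to $\frac1{2\pi}d\arg\phi_1$, is at least $\log(r_1s)$. Equality holds for $w\in S$. Also $n\zeta\le C$ on these curves when $|s-r_2/r_1|\le n^{-1/2}$. By Jensen's inequality, every $X'$ therefore satisfies
\begin{equation}\label{IR}
I_\calR(X')\ge cn^{-1/2}.
\end{equation}

Next, subharmonicity gives, as in \eqref{sandwich},
$$I(X\setminus\{z_j\},z)\le C\,e^{2\beta(\bar U_n+h(z))}\,(|z-z_j|+\eps)^{-2\beta},\qquad z\in V.$$
By Lemma \ref{local}, with probability tending to $1$, every square of side $n^{-\beta/2}$ in a fixed grid covering $V$ contains at most $Cn^{1-\beta}$ particles. Since $\beta<1$, it follows that
$$\sum_{z_j\in V}(|z-z_j|+\eps)^{-2\beta}\le Cn\qquad\text{for all }z\in V.$$
By Lemma \ref{global}, $V$ contains at least $cn$ particles with probability tending to $1$. We add these two conditions to $\calG$. By Markov's inequality, on $\calG$ at least $cn/2$ of the particles $z_j\in V$ satisfy
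\begin{equation}\label{IV}
I_V(X\setminus\{z_j\})\le C_T\,n^{\beta/2}s_2^{2\beta Y_n}.
\end{equation}

Fix $0<\vartheta<1-\beta$, and put $k_n=\frac{1-\beta-\vartheta}{4\beta\log s_2}\log n$. If $\calG$ occurs and $Y_n\le k_n$, then by \eqref{IR} and \eqref{IV} these particles have $X\setminus\{z_j\}\in\calB$, where
$$\calB:=\big\{X'\,;\,I_V(X')\le C_T\,n^{1-\vartheta/2}I_\calR(X'),\ \#(X'\cap\calR)\le k_n\big\}.$$
Using exchangeability and conditioning on $X'$, we get
\begin{align*}
\tfrac c2\,\Prob_n(\calG,\,Y_n\le k_n)&\le\Prob_n(z_1\in V,\,X'\in\calB)\\
&\le C_T\,n^{1-\vartheta/2}\,\Prob_n(z_1\in\calR,\,X'\in\calB)\le C_T\,n^{-\vartheta/2}(k_n+1).
\end{align*}
The right side tends to $0$. Letting $\vartheta\to0$ and shrinking the ring, we obtain the lower bound, which completes the proof.
\end{proof}

\end{document}
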